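\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\P{\mathbb{P}}
\def\bT{\mathbf{T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Rational points on multilinear complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Manin--Peyre conjecture for every smooth complete intersection of $R$ divisors of multidegree $(1,\dots,1)$ in a product of $k$ projective spaces, provided that each factor has more than $kR$ homogeneous coordinates. The same hypothesis gives the Hardy--Littlewood formula for the integer solutions in a cube, and for this formula it is best possible. We also allow the equations to involve different subsets of the factors.
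\end{abstract}

\section{Introduction}

In this paper we count the integer solutions $x=(x_1,\dots,x_k)$ of systems
\begin{equation}\label{eq:F}
F_1(x)=\dots=F_R(x)=0,\qquad x_j\in\Z^{n_j},\quad n_j\ge2 .
\end{equation}
Each $F_\rho$ has integer coefficients and a nonempty \emph{support} $I_\rho\subset\{1,\dots,k\}$: it is linear in every $x_j$ with $j\in I_\rho$ and does not involve the other vectors. We write
\[
N=\sum_j n_j,\quad n=\min_j n_j,\quad R_j=\#\{\rho: j\in I_\rho\},\quad e_j=n_j-R_j,\quad K=\sum_jR_j .
\]
Thus $K$ is the sum of the degrees of the equations. In the \emph{basic case} every $F_\rho$ involves all $k$ vectors, and $K=kR$. The system is called \emph{nonsingular} if its Jacobian matrix has rank $R$ at every complex solution with all $x_j\ne0$. It then defines a smooth complete intersection $X\subset\prod_j\P^{n_j-1}$. By Bertini's theorem a general system is nonsingular.

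If all $e_j$ are positive then $X$ is a Fano variety, and the conjecture of Manin \cite{FMT} and Peyre \cite{Peyre} predicts the number of its rational points of bounded height. The associated affine problem is to find the asymptotics of
\[
Z(T)=\#\{x\in\Z^N: |x|\le T,\ x\text{ solves \eqref{eq:F}}\},
\]
where $|\cdot|$ is the maximum norm. The expected order of $Z(T)$ is $T^{N-K}$.

One nondegenerate bilinear equation defines a flag variety, for which the conjecture is known \cite{FMT,Thunder,Robbiani,Spencer}. In general $X$ is not homogeneous, and earlier work relies on the circle method. Mignot \cite{Mignot} treated one trilinear equation in many variables. Blomer and Br\"udern \cite{BB} treated one diagonal equation, and Kim and Wang \cite{KW} systems of diagonal equations. For general bihomogeneous systems Schindler \cite{Sch1,Sch2} adapted the method of Birch \cite{Birch}, which needs at least of order $R^2$ variables. Hochfilzer \cite{Hoch} used the ideas of Rydin Myerson \cite{RM} to make this linear in $R$. For a nonsingular bilinear system he counts the solutions with $|x_1|\le T^b$, $|x_2|\le T$, where $b\geq1$, provided that $n>(2b+2)R$ and $N>(4b+5)R$. He notes that $n>(b+1)R$ is in general necessary, and raises the problem of counting with the exceptional vectors removed. We will show that in the bilinear case $n>2R$ suffices for cubes, and also for boxes of every shape once a closed subset is removed. For arbitrary $k$ our condition is $n>K$.

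Our starting point is a comparison of boxes of different sizes. Let $\gamma(u)=e^{-\pi\|u\|^2}$, with the Euclidean norm. For $\bT=(T_1,\dots,T_k)$ put $x/\bT=(x_1/T_1,\dots,x_k/T_k)$ and
\[
\nu(\bT)=\prod_jT_j^{-e_j}\sum_{x\text{ solves \eqref{eq:F}}}\gamma(x/\bT),\qquad b(T)=\nu(T,\dots,T).
\]
Write $x^{(i)}=(x_j)_{j\ne i}$. The equations that involve $x_i$ have the form $M_i(x^{(i)})x_i=0$, with an $R_i\times n_i$ matrix $M_i$. For $1\le h\le R_i$ let $Y_{i,h}\subset\A_\C^{N-n_i}$ be the set of $x^{(i)}$ that solve the other equations and have $\rk M_i(x^{(i)})\le R_i-h$. Put
\[
g=\min_{i,h}\,(\codim Y_{i,h}+R_i-h),
\]
where the empty set has infinite codimension. This is a version for systems of the geometric rank of \cite{KMZ}.

\begin{pro}\label{pro:red}
Consider any system \eqref{eq:F}.
\begin{enumerate}
\item If $1\le S\le T_j'\le T_j$ for all $j$, then
\[
\nu(\bT)\le\nu(\bT')+O\Big(S^{-g}\prod_jT_j^{R_j}\Big).
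\]
The implied constant depends only on $R$ and $n_1,\dots,n_k$, and not on the coefficients.
\item If the system is nonsingular then $g\ge n$.
\end{enumerate}
\end{pro}

The coefficient of $\nu(\bT')$ is exactly $1$, so the inequality can be iterated without loss.

\begin{cor}\label{cor:bound}
For any system \eqref{eq:F} and $T\ge2$ we have
\[
Z(T)\ll\begin{cases}T^{N-K}&\text{if } g>K,\\ T^{N-K}\log T&\text{if } g=K,\\ T^{N-g}&\text{if } g<K.\end{cases}
\]
\end{cor}

To state the asymptotic formulas we need some more notation. From now on in this introduction let $k\ge2$ and $|I_\rho|\geq2$ for all $\rho$. For a nonempty proper subset $J\subset\{1,\dots,k\}$, let $F_J$ be the subsystem of equations with $I_\rho\subset J$. A solution $x_J=(x_j)_{j\in J}$ of $F_J$ with nonzero components is \emph{regular} if, after substituting it, the remaining equations form a nonsingular system in the vectors $x_j$, $j\notin J$. Let $U\subset X$ be the set of points all of whose subtuples $x_J$ are regular. It is open and dense under the hypotheses below. A hat denotes the cone over a set, with all $x_j\neq 0$.

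For each place $v$ let $\mu_v$ be the Leray measure $|dx/(dF_1\cdots dF_R)|_v$ on $\hat X(\Q_v)$. The local densities are
\[
\sigma_\infty=\mu_\infty([-1,1]^N),\qquad \sigma_p=\mu_p(\Z_p^N),\qquad\text{and we put}\quad\sigma=\sigma_\infty\prod_p\sigma_p .
\]

\begin{thm}\label{thm:box}
Assume that \eqref{eq:F} is nonsingular and that $n>K$. Then $0<\sigma<\infty$, and the following hold.
\begin{enumerate}
\item $Z(T)\sim\sigma T^{N-K}$ as $T\to\infty$.
\item As $\min_jT_j\to\infty$, with no restriction on the relative sizes of the $T_j$,
\[
\#\{x\in\hat U\cap\Z^N: |x_j|\le T_j\text{ for all }j\}\sim\sigma\prod_jT_j^{e_j}.
\]
The left side is $O(\prod_jT_j^{e_j})$ for all $T_1,\dots,T_k\ge1$.
\end{enumerate}
\end{thm}

\begin{rem}
In the basic case the hypothesis $n>kR$ is sharp. The solutions in which one vector vanishes already number at least $T^{N-n}$. For $n=kR$ they have the order of the main term, and for $n<kR$ every nonsingular system has $Z(T)\asymp T^{N-n}$ by Corollary~\ref{cor:bound}.
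\end{rem}

Representing points by primitive integer vectors, we take the anticanonical height $H(x)=\prod_j|x_j|^{e_j}$. Summing over boxes gives our main result.

\begin{thm}\label{thm:main}
Assume that \eqref{eq:F} is nonsingular and that $n>K$. Then $X$ is a Fano variety of Picard rank $k$, and
\[
\#\{x\in U(\Q):H(x)\le B\}\sim\frac{\sigma}{2^k\,(k-1)!\,\zeta(e_1)\cdots\zeta(e_k)}\,B(\log B)^{k-1}.
\]
The constant is the one predicted by Peyre. In particular the Manin--Peyre conjecture holds, for this height, for every smooth complete intersection over $\Q$ of $R$ divisors of multidegree $(1,\dots,1)$ in $\prod_{j=1}^k\P^{n_j-1}$ with all $n_j>kR$.
\end{thm}

We obtain leading terms only, and we do not reach the full Fano range $n_j>R_j$.

Section~\ref{sec:red} proves Proposition~\ref{pro:red} and reduces boxes of arbitrary shape to cubes. Section~\ref{sec:back} collects what we need about lattices, points on varieties and the geometry of $X$. In Section~\ref{sec:cube} we prove an upper bound with the correct constant for cubes. In Section~\ref{sec:proofs} we match it with a lower bound and deduce the two theorems.

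We do not use the circle method. Fixing all vectors but one and counting in the resulting lattice is a classical device, see for example \cite{Thunder}. The point here is to use it for each vector in turn, and only to compare two counts, so that the shape of the lattices need not be known in advance. Kim and Yeon \cite{KY} have recently obtained the Hardy--Littlewood formula for smooth intersections of $R$ quadrics in more than $4R$ variables. For $k=2$ and $n_1=n_2$ our threshold is the same, but for $R\ge2$ such a bilinear system is singular as a system of quadrics, so their theorem does not apply to it.

\section{Reduction to cubes}\label{sec:red}

\subsection{Shrinking one side}

Let $\Lambda\subset\R^m$ be a lattice of rank $r$, with dual lattice $\Lambda^*$ in its real span. Poisson summation gives
\begin{equation}\label{eq:poisson}
\theta_\Lambda(t):=\sum_{y\in\Lambda}\gamma(y/t)=\frac{t^r}{\det\Lambda}\,\theta^*_\Lambda(t),\qquad\theta^*_\Lambda(t):=\sum_{\xi\in\Lambda^*}\gamma(t\xi)\ge1 .
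\end{equation}
Hence $t^{-r}\theta_\Lambda(t)$ is non-increasing in $t$. In particular, if $\Lambda\subset\Z^m$ and $t\ge1$, then
\begin{equation}\label{eq:trivial}
\theta_\Lambda(t)\le t^r\theta_{\Z^m}(1)\ll_m t^r .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{pro:red}, part 1]
We may change one side $T_i$ at a time. Fix an integral $x^{(i)}$ that solves the equations not involving $x_i$, and suppose that $M_i(x^{(i)})$ has rank $R_i-h$. The admissible $x_i$ form a lattice $\Lambda\subset\Z^{n_i}$ of rank $e_i+h$. Their contribution to $\nu(\bT)$ is
\[
T_i^{-e_i}\theta_\Lambda(T_i)\prod_{j\ne i}T_j^{-e_j}\gamma(x_j/T_j).
\]
If $h=0$, this does not decrease when $T_i$ is replaced by $T_i'$.

Let $h\ge1$, so that $x^{(i)}\in Y_{i,h}$. Divide $\R^{N-n_i}$ into cubes of side $S$. By Lemma~\ref{lem:points}(1) below, each contains $O(S^{\dim Y_{i,h}})$ integer points of $Y_{i,h}$, uniformly in the coefficients. The maxima of $\prod_{j\neq i}\gamma(x_j/T_j)$ on these cubes have sum $O(\prod_{j\ne i}(T_j/S)^{n_j})$. By \eqref{eq:trivial}, all $x^{(i)}$ with $h\geq1$ therefore contribute
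\begin{equation}\label{eq:deg}
\ll\sum_{h=1}^{R_i}T_i^{h}\,S^{-\codim Y_{i,h}}\prod_{j\ne i}T_j^{R_j}\ll S^{-g}\prod_jT_j^{R_j},
\end{equation}
since $T_i^{h-R_i}\le S^{h-R_i}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bound}]
Part 1 gives $b(2T)\le b(T)+O(T^{K-g})$ for $T\geq1$. Sum this over dyadic scales, and use $b(T)\ll1$ for $1\le T\le2$ together with $Z(T)\ll T^{N-K}b(T)$.
\end{proof}

\subsection{Nonsingular systems}

\begin{proof}[Proof of Proposition~\ref{pro:red}, part 2]
Let $V$ be the variety of pairs $(a,x^{(i)})$ such that $a\in\C^{R_i}\setminus\{0\}$, $aM_i(x^{(i)})=0$, and $x^{(i)}$ solves the equations not involving $x_i$. Its fibres over $Y_{i,h}$ have dimension at least $h$. It is therefore enough to show that $V$ has codimension at least $n$ in $\A^{R_i}\times\A^{N-n_i}$.

Suppose that a component $V_0$ has codimension $c<n$. Then $V_0$ lies in none of the subspaces $x_j=0$, so it has a smooth point $(a,x^{(i)})$ with all $x_j\ne0$. The $n_i$ entries of $aM_i$ vanish on $V_0$, so their differentials at this point lie in the conormal space, which has dimension $c<n_i$. Hence there is a vector $x_i\ne0$ such that the function $aM_i(x^{(i)})x_i$ has zero differential in the variables $(a,x^{(i)})$.

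The derivatives in $a$ give $M_i(x^{(i)})x_i=0$, so $x$ solves \eqref{eq:F}. The nontrivial combination $\sum_{\rho:\,i\in I_\rho}a_\rho F_\rho$ has zero derivatives in $x^{(i)}$ at $x$. Its derivatives in $x_i$ vanish as well, because $aM_i(x^{(i)})=0$. This contradicts nonsingularity.
\end{proof}

\subsection{Boxes of arbitrary shape}

For the rest of the paper the system is nonsingular, $|I_\rho|\ge2$ for all $\rho$, and $n>K$. For the sake of induction we allow $R=0$, and also $k=1$, in which case $R=0$ and $U=X=\P^{n_1-1}$. Note that $K\geq2R$ and that all $e_j\ge2$. Put $\kappa=1/(2K+1)$. If $S\geq1$ and all $T_j\le S^{1+\kappa}$, then
\begin{equation}\label{eq:kappa}
S^{-n}\prod_jT_j^{R_j}\le S^{-1/2}.
\end{equation}

For $0\le h<k$ let $\nu^h(\bT)$ be the part of $\nu(\bT)$ coming from those $x$ for which $(x_1,\dots,x_j)$ is regular for every $1\le j\le h$. Thus $\nu^0=\nu$ and $\nu^{h}\le\nu^{h-1}$, and every point of $\hat U$ is counted by $\nu^{k-1}$.

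\begin{lem}\label{lem:descent}
We have $\nu(\bT)\ll1$ whenever $1\le S\le T_j\le S^{1+\kappa}$ for all $j$. In particular $b(T)\ll 1$ for $T\ge1$. Moreover, if $2\le T_1\le\dots\le T_k$ then
\[
\nu^{k-1}(\bT)\le b(T_1)+O(T_1^{-1/2}).
\]
\end{lem}

\begin{proof}
The proof of Corollary~\ref{cor:bound} gives $b(T)\ll1$, since $g\geq n>K$. The first claim then follows from Proposition~\ref{pro:red} and \eqref{eq:kappa}.

Let $1\le h<k$ and $T_h\le S\le S'\le S^{1+\kappa}$. Fix a regular integral $(x_1,\dots,x_h)$. The remaining equations form a nonsingular system in $x_{h+1},\dots,x_k$, with the same numbers $R_j$ for $j>h$. Apply Proposition~\ref{pro:red} to it with the cubes of sides $S'$ and $S$. The error term is uniform in $(x_1,\dots,x_h)$. Multiply by $\prod_{j\le h}T_j^{-e_j}\gamma(x_j/T_j)$ and sum over the tuples allowed in $\nu^h$. These weights have total $O(\prod_{j\le h}T_j^{R_j})$, so by \eqref{eq:kappa}
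\[
\nu^h(T_1,\dots,T_h,S',\dots,S')\le\nu^h(T_1,\dots,T_h,S,\dots,S)+O(S^{-1/2}).
\]
Use this along the sequence $T_h,\ T_h^{1+\kappa},\ T_h^{(1+\kappa)^2},\dots$, stopped at $T_{h+1}$. As $T_h\ge2$, the errors add up to $O(T_h^{-1/2})$. Hence
\[
\nu^h(T_1,\dots,T_h,T_{h+1},\dots,T_{h+1})\le\nu^{h-1}(T_1,\dots,T_h,T_h,\dots,T_h)+O(T_h^{-1/2}).
\]
Now take $h=k-1,\dots,1$ in turn.
\end{proof}

\section{Technical background}\label{sec:back}

\subsection{Gaussian sums over lattices}

\begin{lem}\label{lem:lattice}
Let $\Lambda\subset\R^m$ be a lattice of rank $r$, and let $t>0$.
\begin{enumerate}
\item For every $c\in\R^m$ we have $\sum_{y\in\Lambda}\gamma((y-c)/t)\le\theta_\Lambda(t)$.
\item If $\lambda_1\le\dots\le\lambda_r$ are the successive minima of $\Lambda^*$, then $\theta^*_\Lambda(t)\asymp_r\prod_i\max(1,(t\lambda_i)^{-1})$.
\item If all nonzero vectors of $\Lambda$ have length at least $L$, then $\sum_{y\in\Lambda\setminus\{0\}}\gamma(y-c)\to0$ as $L\to\infty$, uniformly in $\Lambda$ and for $c$ in a bounded set.
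\end{enumerate}
\end{lem}

\begin{proof}
These facts are standard; compare \cite{Ban}. For (1), projecting $c$ to the span of $\Lambda$ only increases the sum. The shift then multiplies each term on the dual side of \eqref{eq:poisson} by a number of modulus one. Part (2) follows from the corresponding count of lattice points in a ball \cite[Lemma 12.4]{Dav}. For (3), note that a ball of radius $s\ge L$ contains $O_m((s/L)^m)$ points of $\Lambda$.
\end{proof}

\subsection{Points on varieties}

\begin{lem}\label{lem:points}
Let $Y\subset\A^m$ be defined by polynomials with integer coefficients, and suppose that $Y_\C$ has dimension at most $D$.
\begin{enumerate}
\item Every axis-parallel cube of side $S\ge1$ contains $O(S^D)$ integer points of $Y$. The constant depends only on $m$ and on a bound for the degrees of the defining polynomials.
\item $\#Y(\mathbb F_p)\ll_Y p^D$ for all primes $p$.
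\item For fixed $p$, the set $Y(\Z_p)$ meets $O_{Y,p}(p^{aD})$ residue classes modulo $p^a$.
\item For $L\ge1$, the points of $[-A,A]^m$ within distance $1/L$ of $Y(\R)$ are covered by $O_{Y,A}(L^D)$ cubes of side $1/L$.
\item If $D\le m-2$, then there are $O_{Y,A}(T^{D+1})$ points $x\in\Z^m$ with $|x|\le AT$ that reduce to a point of $Y(\mathbb F_p)$ for some prime $p>T$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), B\'ezout's theorem bounds the number and the degrees of the irreducible components. On a component of positive dimension choose a non-constant coordinate, fix its value in $O(S)$ ways, and use induction on the dimension. The same argument gives (2), since $Y_{\mathbb F_p}$ has dimension at most $D$ for all but finitely many $p$. Part (3) is due to Serre \cite[\S3]{Serre} and Oesterl\'e \cite{Oes}. Part (4) follows from Wongkew's bound for the volume of a tubular neighbourhood \cite{Wong}. Part (5) is Ekedahl's sieve in the quantitative form of Bhargava \cite[Theorem 3.3]{Bha}.
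\end{proof}

\subsection{The geometry of $X$}

Let $X_J\subset\prod_{j\in J}\P^{n_j-1}$ be the variety defined by $F_J$. A prime will refer to the case $J=\{1,\dots,k-1\}$. Thus $x=(x',x_k)$, the system $F'$ has $R'=R-R_k$ equations in $N'=N-n_k$ variables, and it defines $X'$. We write $M=M_k$ and $Y=Y_{k,1}$. By Proposition~\ref{pro:red},
\begin{equation}\label{eq:codim}
\dim Y\le N'-(n-R_k+1).
\end{equation}

\begin{lem}\label{lem:geom}
\begin{enumerate}
\item Each $F_J$ is nonsingular, and the projection $X\to X_J$ is surjective.
\item $X$ is geometrically irreducible and rational over $\Q$.
\item The regular points form a dense open subset of $X_J$. Hence $U$ is dense and open in $X$.
\item The geometric Picard group of $X$ is freely generated by the hyperplane classes $H_1,\dots,H_k$, which also generate the effective cone. The anticanonical class is $\sum_j e_jH_j$.
\end{enumerate}
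\end{lem}

\begin{proof}
A point of $X_J$ can be extended one vector at a time, since each step imposes at most $R_j<n_j$ linear equations. A dependence among the gradients of $F_J$ persists at the extended point. This proves (1). In particular $F'$ satisfies our standing assumptions.

The fibres of $X\to X'$ are linear spaces. By induction $X$ is geometrically connected, and being smooth it is geometrically irreducible. By \eqref{eq:codim} the locus $\rk M<R_k$ has codimension at least $n-R+1\ge2$ in $X'$. Over its complement $X$ is a projective bundle. This gives (2).

The map $X\to X_J$ is smooth at $x$ exactly when the equations outside $F_J$ have a Jacobian of full rank with respect to the vectors outside $J$. So (3) follows from properness and generic smoothness.

The solutions with $\rk M(x')=R_k-h$, where $h\geq1$, form a set of dimension at most $\dim Y_{k,h}+e_k+h\le N-n$. They therefore have codimension at least $n-R\ge2$ in $X$. Hence $\Pic X=\Pic X'\oplus\Z H_k$ over $\overline\Q$, and we use induction. Since $e_j\geq2$, lines in the fibres of the projection forgetting $x_j$ cover $X$. They have degree $\delta_{ij}$ against $H_i$, which determines the effective cone. The last claim is adjunction.
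\end{proof}

\subsection{Local densities}

Suppose that $M(x')$ has rank $R_k$. For real $x'$ put $\Delta(x')=\det(MM^t)^{1/2}$. For $x'\in\Z_p^{N'}$ let $d_p(x')$ be the largest power of $p$ dividing all maximal minors of $M(x')$. At points of smaller rank we put $\Delta=0$ and $d_p=\infty$, and if $R_k=0$ we put $\Delta=d_p=1$. On $\hat\Z^{N'}=\prod_p\Z_p^{N'}$ let $d=\prod_pd_p$. For integral $x'$ with $M(x')$ of rank $R_k$, the lattice $\Lambda(x')=\ker M(x')\cap\Z^{n_k}$ has rank $e_k$, and
\[
\det\Lambda(x')=\Delta(x')/d(x').
\]
Multiplying $x_j$ by $t>0$ multiplies $R_j-R_j'$ rows of $M$ by $t$. With $\bT'=(T_1,\dots,T_{k-1})$ it follows that
\begin{equation}\label{eq:w}
w(x'):=\frac{\gamma(x'/\bT')}{\det\Lambda(x')}\prod_{j<k}T_j^{-e_j}=\frac{d(x')}{\Delta(x'/\bT')}\,\gamma(x'/\bT')\prod_{j<k}T_j^{-e_j'} .
\end{equation}
By \eqref{eq:poisson}, if $F'(x')=0$ then the solutions above $x'$ contribute $w(x')\theta^*_{\Lambda(x')}(T_k)$ to $\nu(\bT)$.

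The cone over a proper closed subset of $X$ is $\mu_v$-null, because $X$ is smooth and irreducible. Hence $\mu_v$ is obtained by integrating the Leray measures on the spaces $\ker M(x')$ against $\mu_v'$. For $v=\infty$ the fibre measure is $\Delta(x')^{-1}$ times Lebesgue measure. For $v=p$ and $x'\in\Z_p^{N'}$ it is the Haar measure that gives $\ker M(x')\cap\Z_p^{n_k}$ the mass $d_p(x')$, as one sees from the Smith normal form. By induction, $\sigma_p\ge1$ and $\sigma_\infty>0$.

We will work on $\R^N\times\hat\Z^N$ with the measure
\[
\mu=\gamma\mu_\infty\otimes\prod_p\mu_p,\qquad\text{of mass}\quad\|\mu\|=\Big(\int\gamma\,d\mu_\infty\Big)\prod_p\sigma_p\in(0,\infty].
\]
Once $\|\mu'\|$ is known to be finite, monotone convergence gives
\begin{equation}\label{eq:mass}
\|\mu\|=\int\frac{d(z')}{\Delta(u')}\,d\mu'(u',z').
\end{equation}

\section{The equations in a cube}\label{sec:cube}

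\subsection{Preliminary observations}

Both theorems of the introduction will follow from an equidistribution statement. Let
\[
m_\bT=\prod_jT_j^{-e_j}\sum_{x\in\hat U\cap\Z^N}\gamma(x/\bT)\,\delta_{(x/\bT,\,x)},
\]
a finite measure on $\R^N\times\hat\Z^N$.

\begin{thm}\label{thm:equi}
The mass $\|\mu\|$ is finite, and $m_\bT\to\mu$ weakly as $\min_j T_j\to\infty$. When $T_1=\dots=T_k$, the same holds with the sum extended over all integer solutions of \eqref{eq:F}.
\end{thm}

We argue by induction on $k$. For $k=1$ there are no equations and the statement is clear. Let $k\ge2$ and assume the theorem for all the subsystems $F_J$. The aim of this section is the following bound.

\begin{pro}\label{pro:upper}
We have $\limsup_{T\to\infty}b(T)\le\|\mu\|$.
\end{pro}

Throughout the section $\bT=(T,\dots,T)$. By \eqref{eq:deg}, the $x'$ with $\rk M(x')<R_k$ contribute $O(T^{K-n})=o(1)$ to $b(T)$. Let $\Omega_0$ be the set of the other integer solutions of $F'$. For $\Omega\subset\Omega_0$ write
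\[
b(T;\Omega)=T^{K-N}\sum_{x'\in\Omega}\gamma(x'/T)\,\theta_{\Lambda(x')}(T)
\]
for the contribution of $\Omega$.

\begin{lem}\label{lem:local}
Let $1\le L\le T$. Suppose that $\Omega\subset\Omega_0$ is contained in a union of $E$ residue classes modulo $L$, where $L$ is an integer, or in a union of $E$ cubes of side $T/L$. Then
\[
b(T;\Omega)\ll EL^{K-R_k-N'}.
\]
In particular $b(T;\Omega)\ll C L^{-2}$ if $E\le CL^{N'-(n-R_k+1)}$.
\end{lem}

\begin{proof}
We may take $E=1$. Since $\Lambda(x')$ has rank $e_k$, we have $\theta_{\Lambda(x')}(T)\le L^{e_k}\theta_{\Lambda(x')}(T/L)$. If $\Omega$ lies in the class of $c$ modulo $L$, this gives
\[
b(T;\Omega)\le T^{K-N}L^{e_k}\sum_{\substack{x\text{ solves \eqref{eq:F}}\\ x'\equiv c\bmod L}}\gamma(x'/T)\,\gamma(Lx_k/T).
\]
Fix all vectors except one $x_j$ with $j<k$. The $x_j$ that solve \eqref{eq:F} then form either the empty set or a subgroup $\Gamma$ of $\Z^{n_j}$. Those in a given class modulo $L$ form the empty set or a coset of $\Gamma\cap L\Z^{n_j}$. By Lemma~\ref{lem:lattice}(1), replacing $c_j$ by $0$ does not decrease the sum. We do this for $j=1,\dots,k-1$ and then divide $x'$ by $L$, which preserves the equations. The sum becomes $(T/L)^{N-K}b(T/L)$, and $b(T/L)\ll1$ by Lemma~\ref{lem:descent}. As $e_k-N=-R_k-N'$, the bound follows.

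For a cube with centre $c$, bound its characteristic function by $O(\gamma(L(x'-c)/T))$, and again use Lemma~\ref{lem:lattice}(1) to replace each $c_j$ by $0$. The last claim holds because $K-n-1\le-2$.
\end{proof}

\subsection{The proof of Proposition~\ref{pro:upper}}

Let $\varepsilon>0$. We remove five subsets of $\Omega_0$, each contributing $O(\varepsilon)$ to $b(T)$ when $T$ is large. The parameters below do not depend on $T$. We use \eqref{eq:codim} without further comment.

\emph{Large vectors.} If $|x'|>AT$, then $\gamma(x'/T)\le e^{-\pi A^2/2}\gamma(x'/(\sqrt2\,T))$. These $x'$ contribute $O(e^{-\pi A^2/2}b(\sqrt2\,T))$. We fix $A$ so large that this is $O(\varepsilon)$, and assume from now on that $|x'|\le AT$.

\emph{Large primes.} If $p\mid d(x')$ then $x'$ reduces to a point of $Y(\mathbb F_p)$. By Lemmas~\ref{lem:points}(2) and~\ref{lem:local}, the $x'$ for which this happens with some $Q<p\le T$ contribute $O(\sum_{p>Q}p^{-2})$. This is $O(\varepsilon)$ for $Q=1/\varepsilon$. By Lemma~\ref{lem:points}(5) and \eqref{eq:trivial}, those for which it happens with some $p>T$ contribute
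\[
\ll_A T^{K-N}\cdot T^{N'-n+R_k}\cdot T^{e_k}=T^{K-n}=o(1).
\]

\emph{Small primes.} For each $p\le Q$ remove the residue classes modulo $p^a$ that meet $Y(\Z_p)$. By Lemmas~\ref{lem:points}(3) and~\ref{lem:local} they contribute $O_p(p^{-2a})$, and we fix $a$ so that the total is at most $\varepsilon$. The solutions of $F'$ in $\Z_p^{N'}$ outside these classes form a compact set on which $M$ has full rank. So $d_p$ is bounded there. Hence all remaining $x'$ satisfy $d(x')=\prod_{p\le Q}d_p(x')\le D$, for some $D=D(\varepsilon)$.

\emph{The real place.} Remove the $x'$ for which $x'/T$ is at distance less than $1/L$ from $Y(\R)$. By Lemmas~\ref{lem:points}(4) and~\ref{lem:local} they contribute $O_A(L^{-2})$, which is at most $\varepsilon$ for a suitable $L$. By compactness, all remaining $x'$ satisfy $\Delta(x'/T)\ge\delta$ for some $\delta=\delta(\varepsilon)>0$.

\emph{Short dual vectors.} By Lemma~\ref{lem:lattice}(3) there is a $C=C(\varepsilon)\geq1$ such that $\theta^*_\Lambda(T)\le1+\varepsilon$ whenever the first minimum $\lambda_1$ of $\Lambda^*$ exceeds $C/T$. Put $S=T^{1/(1+\kappa)}$. If $\lambda_1\le C/T$, then Lemma~\ref{lem:lattice}(2) gives
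\[
\frac{\theta^*_\Lambda(S)}{\theta^*_\Lambda(T)}\gg\frac{(S\lambda_1)^{-1}}{\max(1,(T\lambda_1)^{-1})}\ge\frac{T}{CS}.
\]
So the $x'$ for which $\Lambda(x')$ has this property contribute
\[
\ll\frac{CS}{T}\sum_{x'\in\Omega_0}w(x')\theta^*_{\Lambda(x')}(S)\le\frac{CS}{T}\,\nu(T,\dots,T,S)=o(1),
\]
by Lemma~\ref{lem:descent}.

By \eqref{eq:w}, the $x'$ that remain contribute at most
\[
(1+\varepsilon)\,T^{K'-N'}\sum_{F'(x')=0}\gamma(x'/T)\,\Psi(x'/T,x'),\qquad \Psi(u',z')=\frac{\min\big(D,\prod_{p\le Q}d_p(z')\big)}{\max(\delta,\Delta(u'))}.
\]
The function $\Psi$ is bounded and continuous on $\R^{N'}\times\hat\Z^{N'}$. By the induction hypothesis this expression tends to $(1+\varepsilon)\int\Psi\,d\mu'$, which is at most $(1+\varepsilon)\|\mu\|$ by \eqref{eq:mass}. Letting $\varepsilon\to0$ proves the proposition.\qed

\section{The proofs of the asymptotic formulas}\label{sec:proofs}

\subsection{Equidistribution}

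\begin{proof}[The proof of Theorem~\ref{thm:equi}]
Let $\bT$ run through a sequence with $\min_j T_j\to\infty$. The statement is symmetric in the $k$ vectors, so after passing to a subsequence we may assume that $T_1\le\dots\le T_k$. Let $W\subset U'$ be the set of $x'$ all of whose subtuples, including $x'$ itself, are regular for the system \eqref{eq:F}. It is dense and open in $X'$ by Lemma~\ref{lem:geom}, and $M$ has full rank on $\hat W$. Define $m^W_\bT$ in the same way as $m_\bT$, but summing over all $x'\in\hat W\cap\Z^{N'}$ and all $x_k\in\Lambda(x')$. Put $\eta(x')=\theta^*_{\Lambda(x')}(T_k)-1\ge0$. By Lemma~\ref{lem:descent},
\begin{equation}\label{eq:above}
\|m^W_\bT\|=\sum_{x'\in\hat W\cap\Z^{N'}}w(x')(1+\eta(x'))\le\nu^{k-1}(\bT)\le b(T_1)+o(1).
\end{equation}

We first replace the sums over $x_k$ by integrals. Call $\varphi$ a test function if it is a bounded continuous function on $\R^N\times(\Z/q\Z)^N$ for some $q$. When $M(u')$ and the matrices $M(z'_p)$, $p\mid q$, have full rank, put
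\[
\bar\varphi(u',z')=\int_{\ker M(u')}\int\gamma(y)\,\varphi\big((u',y),(z',z)\big)\,dz\,dy ,
\]
where $dz$ is the Haar probability measure on $\prod_{p\mid q}(\ker M(z_p')\cap\Z_p^{n_k})$. The function $\bar\varphi$ is continuous on the open set where it is defined. Let
\[
E_\bT(\varphi)=\sum_{x'\in\hat W\cap\Z^{N'}}w(x')\,\bar\varphi(x'/\bT',x').
\]
By \eqref{eq:w} we have $E_\bT(\varphi)=\int\psi\,dm'_{\bT'}$. Here $\psi=d(z')\bar\varphi(u',z')/\Delta(u')$ if $u'\in\hat W(\R)$ and $\bar\varphi$ is defined, and $\psi=0$ otherwise. If $\varphi\ge0$, then $\psi$ is non-negative and lower semicontinuous on the closed set $\{F'(u')=0\}$, which carries all the measures involved. The induction hypothesis therefore gives
\begin{equation}\label{eq:below}
\liminf E_\bT(\varphi)\ge\int\psi\,d\mu'=\int\varphi\,d\mu\qquad(\varphi\ge0).
\end{equation}

Take $\varphi=1$ and compare with \eqref{eq:above}. Since $b$ is bounded, $\|\mu\|$ is finite. By Proposition~\ref{pro:upper} the two bounds meet, so that
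\begin{equation}\label{eq:tight}
E_\bT(1)\to\|\mu\|,\qquad\nu^{k-1}(\bT)\to\|\mu\|,\qquad\sum_{x'\in\hat W\cap\Z^{N'}}w(x')\eta(x')\to0 .
\end{equation}
Applying \eqref{eq:below} to $\sup|\varphi|\pm\varphi$ for real $\varphi$, we see that $E_\bT(\varphi)\to\int\varphi\,d\mu$ for every test function.

Now let $\varphi(u,z)=e^{2\pi i(t\cdot u+\beta\cdot z)}$ with $t\in\R^N$ and $\beta\in q^{-1}\Z^N$. Fix $x'$ and write $\Lambda=\Lambda(x')$. Let $\bar t$ and $\bar\beta$ be the orthogonal projections of $t_k$ and $\beta_k$ to the span of $\Lambda$, so that $q\bar\beta\in\Lambda^*$. By Poisson summation, the solutions above $x'$ contribute
\[
w(x')\,e^{2\pi i(t'\cdot(x'/\bT')+\beta'\cdot x')}\sum_{\xi\in\Lambda^*}\gamma\big(T_k(\xi-\bar\beta)-\bar t\,\big)
\]
to $\int\varphi\,dm^W_\bT$. If $\bar\beta\in\Lambda^*$, the term $\xi=\bar\beta$ equals $w(x')\bar\varphi(x'/\bT',x')$. If $\bar\beta\notin\Lambda^*$, then $\bar\varphi(x'/\bT',x')=0$.

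Let $0<\varepsilon<1$. If $\eta(x')\le\varepsilon$, every nonzero vector of $q^{-1}T_k\Lambda^*$ has length at least $q^{-1}(\pi^{-1}\log(1/\varepsilon))^{1/2}$. By Lemma~\ref{lem:lattice}(3) the terms with $\xi\ne\bar\beta$ then total at most $\omega(\varepsilon)w(x')$ in absolute value, where $\omega(\varepsilon)\to0$ as $\varepsilon\to0$, for fixed $t$ and $q$. If $\eta(x')>\varepsilon$, the contribution of $x'$ differs from $w(x')\bar\varphi(x'/\bT',x')$ by at most $w(x')(2+\eta(x'))$. Hence
\[
\Big|\int\varphi\,dm^W_\bT-E_\bT(\varphi)\Big|\le\omega(\varepsilon)E_\bT(1)+(1+2/\varepsilon)\sum_{x'}w(x')\eta(x').
\]
By \eqref{eq:tight} it follows that $\int\varphi\,dm^W_\bT\to\int\varphi\,d\mu$ for every character $\varphi$ of $\R^N\times\hat\Z^N$. L\'evy's continuity theorem gives $m^W_\bT\to\mu$ weakly.

It remains to compare $m^W_\bT$ with $m_\bT$. The points counted by $m_\bT$ but not by $m^W_\bT$ have mass at most $\nu^{k-1}(\bT)-\|m^W_\bT\|$, which tends to $0$. For the points counted by $m^W_\bT$ but not by $m_\bT$, the vector $x/\bT$ lies in the set of real solutions outside $\hat U$. This set is closed and $\mu_\infty$-null, so these points also have mass tending to $0$. Thus $m_\bT\to\mu$.

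Finally let $T_1=\dots=T_k=T$. The measure formed with all integer solutions dominates $m_\bT$ and has mass $b(T)$. By Proposition~\ref{pro:upper} the difference has mass tending to $0$. This completes the induction.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{thm:box}]
Since $0<\|\mu\|<\infty$, we have $0<\sigma<\infty$. Multiplying $x_j$ by $t>0$ multiplies $\mu_\infty$ by $t^{e_j}$, so the boundary of $[-1,1]^N$ is $\mu_\infty$-null. We may therefore test the convergence in Theorem~\ref{thm:equi} against the characteristic function of this cube divided by $\gamma$. This gives both asymptotic formulas. The upper bound follows from Lemma~\ref{lem:descent}, after replacing each $T_j$ by $\max(T_j,2)$ and reordering.
\end{proof}

\subsection{Points of bounded height}

\begin{proof}[The proof of Theorem~\ref{thm:main}]
The geometric assertions are contained in Lemma~\ref{lem:geom}. For the count we use a simple form of the hyperbola method of \cite{BB}. Let $N_0(B)$ be the number of $x\in\hat U\cap\Z^N$, not necessarily primitive, with $\prod_j|x_j|^{e_j}\le B$. Put $s_j=e_j\log|x_j|\ge0$. Fix $\delta>0$ and sort the points into the cells
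\[
(l_j-1)\delta<s_j\le l_j\delta\quad(1\le j\le k),\qquad l\in\Z_{\ge0}^k .
\]
By Theorem~\ref{thm:box}(2) and inclusion--exclusion, a cell contains
\[
(\sigma+o(1))\int_{\text{cell}}e^{s_1+\dots+s_k}\,ds
\]
points as $\min_j l_j\to\infty$, and every cell contains $O(e^{\delta(l_1+\dots+l_k)})$ points. For fixed $L$, the cells with $\min_j l_j\le L$ that meet the region $\sum_js_j\le\log B$ contribute $O_{\delta,L}(B(\log B)^{k-2})$. On each cell $\sum_js_j$ varies by at most $k\delta$. We let $B\to\infty$, then $L\to\infty$, and then $\delta\to0$. This gives
\[
N_0(B)\sim\sigma\int_{s_j\ge0,\ \sum s_j\le\log B}e^{s_1+\dots+s_k}\,ds\sim\frac{\sigma}{(k-1)!}\,B(\log B)^{k-1}.
\]
Each rational point has $2^k$ representatives with primitive components. With $\boldsymbol\mu$ the M\"obius function, the number of points of $U(\Q)$ of height at most $B$ is therefore
\[
2^{-k}\sum_{a_1,\dots,a_k\ge1}\boldsymbol\mu(a_1)\cdots\boldsymbol\mu(a_k)\,N_0\big(B/(a_1^{e_1}\cdots a_k^{e_k})\big).
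\]
Since all $e_j\ge2$, dominated convergence yields the stated formula.

We now compute Peyre's constant $\alpha(X)\beta(X)\tau(X)$; see \cite{Peyre}, and \cite{Sch2} for the analogous calculation with two factors. By Lemma~\ref{lem:geom},
\[
\alpha(X)=\frac1{(k-1)!\,e_1\cdots e_k},\qquad\beta(X)=1 .
\]
The convergence factors are $(1-1/p)^k$, and $\tau(X)$ is the measure of the whole adelic space because $X$ is rational. In an affine chart in which one coordinate of each $x_j$ equals $1$, the local Tamagawa measure $\tau_v$ is the Leray measure divided by $\prod_j|x_j|_v^{e_j}$. Writing points of $\hat X$ as $(t_1x_1,\dots,t_kx_k)$, we obtain
\[
d\mu_v=d\tau_v\prod_j|t_jx_j|_v^{e_j}\frac{dt_j}{|t_j|_v}.
\]
Integration over $|t_jx_j|_v\le1$ gives
\[
\sigma_\infty=\tau_\infty(X(\R))\prod_j\frac2{e_j},\qquad\sigma_p=\tau_p(X(\Q_p))\prod_j\frac{1-p^{-1}}{1-p^{-e_j}} .
\]
Hence $\tau(X)=2^{-k}\sigma\prod_j e_j/\zeta(e_j)$, and $\alpha(X)\beta(X)\tau(X)$ is the constant in the theorem.
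\end{proof}

\end{document}
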